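\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Descent Times on Rugged Landscapes: Upper and Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounds are proved for the longest downhill path on the energy landscape of $n$ fully and randomly coupled Ising spins. The best known upper bound is lowered from $n^{7.83}$ to $n^{4+o(1)}$, and to $n^{7/2+o(1)}$ for the spin glass, where a lower bound of $n^{7/4-o(1)}$ disproves a conjecture of quasi-linear convergence.
\end{abstract}

\maketitle

The most elementary dynamics on a landscape is to keep stepping downhill until no downhill step remains. A rugged landscape offers a great many places to stop, and my concern here is how long it can take to reach one of them.

In his overview of the landscape paradigm \cite{Sherrington}, Sherrington uses the energy
\begin{equation}
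H(\sigma)=-\sum_{i<j}J_{ij}\sigma_i\sigma_j ,\qquad \sigma\in\{-1,1\}^n ,
\end{equation}
as a common description of spin glasses, circuit partitioning and neural memories. He pictures deterministic dynamics as descent to a local minimum, and describes random landscapes as typically slow. That account is qualitative and contains no theorem. To make the question quantitative, let a {\em descent} be a sequence of single spin flips each of which strictly lowers $H$, and let $T$ be the number of steps in the longest descent. Thus $T$ is the worst convergence time over all starting states and all rules for choosing among unstable spins.

For specially chosen couplings $T$ is exponential in $n$ \cite{Worst}, but noise changes this. The usual `smoothed' setting \cite{Smoothed} takes all the $J_{ij}$ to be independent and to lie in $[-1,1]$, with arbitrary densities bounded by $\phi$. Here Etscheid and R\"oglin \cite{ER} obtained a quasi-polynomial bound. Angel, Bubeck, Peres and Wei \cite{ABPW} obtained $O(\phi^5n^{15+\eta})$ for every $\eta>0$, noted the consequence for the spin glass, and conjectured that $T\le n(\phi\log n)^c$ for a universal $c$. The best bound known to me is $O(\phi n^{7.83})$, due to Bibak, Carlson and Chandrasekaran \cite{BCC}. Simulations have long suggested that some descents are much longer than linear \cite{Numerics}, but I know of no earlier proof.

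I shall establish two results. In both, `with high probability' means with probability tending to one as $n\to\infty$. The symbol $W$ denotes independent couplings which are either all standard Gaussian, giving the Sherrington--Kirkpatrick model \cite{SK}, or all uniform on $[-1,1]$.

(I) {\em Let the $J_{ij}$ be independent with densities bounded by $\phi$. Fix $0<\eta\le1$ and put $C=\lceil4/\eta\rceil$. With high probability every descent of $Cn$ steps lowers the energy by more than}
\begin{equation}
\delta=\frac{1}{\phi\, n^{1+\eta}} .
\end{equation}
{\em Consequently, with high probability, $T=O(\phi n^{4+\eta})$ if all $|J_{ij}|\le1$, and $T=O(n^{7/2+\eta})$ if $J=W$.}

(II) {\em Fix $\eta>0$. If $J=W$ then, from any state prescribed in advance, with high probability there is a descent of at least $n^{7/4-\eta}$ steps. There are also deterministic $\bar J_{ij}\in\{-1,0,1\}$ such that, for $J=\bar J+W$, with high probability $T\ge n^{9/4-\eta}$.}

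The uniform case of (II) disproves the conjecture of \cite{ABPW}. In that case $(\bar J+W)/2$ also belongs to the smoothed setting, with $\phi=1$. The exponent of $T$ therefore lies between $7/4$ and $7/2$ for the purely random landscape, and between $9/4$ and $4$ for the worst smoothed landscape at fixed $\phi\ge1$.

Two standard tools will be used repeatedly. The first is that a sum $S$ of $N$ independent variables, each either Gaussian of variance at most one or confined to $[-1,1]$, obeys \cite{Standard}
\begin{equation}
\Pr(|S-{\rm E}S|>y)\le2e^{-y^2/2N}. \label{tail}
\end{equation}
The second is that $r$ linearly independent forms in the couplings, with integer coefficients, have joint density at most $\phi^r$ \cite{Density}.

The consequences stated in (I) follow from its first assertion, which gives
\[
T\le Cn\,[1+(\max H-\min H)/\delta].
\]
If all $|J_{ij}|\le1$ the range of $H$ is at most $n^2$. If $J=W$, then (\ref{tail}) and a union bound over states make it at most $2n^{3/2}$ with high probability.

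Let us turn to the first assertion. Write a descent as $\sigma^0,\dots,\sigma^\ell$ and let $h_i(\sigma)=\sum_{j\ne i}J_{ij}\sigma_j$ be the local field. If step $t$ flips spin $i$, the energy falls by the {\em drop} $D_t=2\sigma_i^th_i(\sigma^t)$. Call the step a {\em return} if $i$ has been flipped before, most recently at step $s$. Its {\em return form} is
\begin{equation}
X_t=\tfrac14(D_s+D_t)=\tfrac12\sigma_i^t\,[h_i(\sigma^t)-h_i(\sigma^s)]
=\sigma_i^t\sum_{j\in O}J_{ij}\sigma_j^t , \label{return}
\end{equation}
where $O$ is the set of spins flipped an odd number of times strictly between $s$ and $t$. The coefficients are integers. They are determined by the {\em script} of the descent, meaning the list of spins flipped together with their new signs, and do not depend on the spins which never move. In a descent every $X_t$ is positive, and their sum is at most half the total drop.

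A very slow descent thus forces many forms to be small at once. This is improbable, but the improbability has to outweigh the number of possible scripts. Three facts are needed. The first two show that there are nearly as many independent return forms as moving spins. The third shows that the remaining, linearly dependent, returns add very little to the number of scripts.

(A) {\em In a descent, the forms belonging to the first returns of distinct spins are linearly independent.}

To see this, let $Y_a$ be the form of the first return of spin $a$. The coupling $J_{ab}$ can occur only in $Y_a$ and $Y_b$. Consider the subsequence of steps which flip $a$ or $b$. Each reverses $\sigma_a\sigma_b$, so the coefficients of $J_{ab}$ in their drops alternate in sign. Now $J_{ab}$ occurs in $Y_a$ exactly when the first two flips of $a$ carry the same sign. If it occurs in both $Y_a$ and $Y_b$, the subsequence cannot begin $aa$ or $bb$. It therefore begins $ab$ or $ba$, and the two coefficients are opposite.

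Suppose that $\sum_a\lambda_aY_a$ vanishes identically, with the largest $\lambda_a$ positive, and let $\Lambda$ be the set of spins attaining that largest value. If $a\in\Lambda$ and $J_{ab}$ occurs in $Y_a$, then it must occur in $Y_b$ with the opposite coefficient, and $\lambda_b=\lambda_a$. Hence $\sum_{a\in\Lambda}Y_a$ vanishes identically. This is impossible, since every $Y_a$ is positive at the actual couplings, and (A) follows.

Next, call a run of consecutive steps a {\em block}, and regard it as a descent in its own right. Let $|B|$ be the length of a block $B$ and $V(B)$ the set of spins it flips.

(B) {\em Suppose that a descent has $\ell$ steps and flips $k$ distinct spins, and that each of its blocks satisfies $|B|\le C|V(B)|$. Then its return forms have rank at least $(\ell-k)/C$.}

For a set $Z$ of spins, let $R(B,Z)$ be the rank of the return forms of $B$ after all terms $J_{ij}$ with both $i,j\in Z$ have been deleted. I shall show by induction on $|B|$ that, for every $Z$,
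\begin{equation}
R(B,Z)+|V(B)\cap Z|\ \ge\ \frac{|B|-|V(B)\setminus Z|}{C}. \label{induct}
\end{equation}
Taking the whole descent and $Z$ empty then gives (B).

Suppose first that every spin of $V(B)\setminus Z$ is flipped at least twice in $B$; this includes the empty block. The first-return forms of these spins are untouched by the deletion, so (A) gives $R(B,Z)\ge|V(B)\setminus Z|$. The left side of (\ref{induct}) is then at least $|V(B)|\ge|B|/C$.

Otherwise some spin $x\notin Z$ is flipped exactly once. Let $B_1$ and $B_2$ be the blocks before and after that flip, with spin sets $V_1$ and $V_2$. Each $v\in V_1\cap V_2$ has a return whose two flips lie on opposite sides of the flip of $x$. Its form contains $J_{vx}$, which is not deleted and occurs in no other return form of $B$. These forms therefore add $|V_1\cap V_2|$ to the rank of the forms internal to $B_1$ and $B_2$. Moreover, deleting all couplings within $Z\cup V_1$ annihilates the forms of $B_1$. By rank and nullity,
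\[
R(B,Z)\ge|V_1\cap V_2|+R(B_1,Z)+R(B_2,Z\cup V_1).
\]
We also have the identities
\begin{align*}
|V(B)\cap Z|+|V_1\cap V_2|&=|V_1\cap Z|+|V_2\cap(Z\cup V_1)|,\\
|B|-|V(B)\setminus Z|&=\big(|B_1|-|V_1\setminus Z|\big)+\big(|B_2|-|V_2\setminus(Z\cup V_1)|\big).
\end{align*}
Adding (\ref{induct}) for $(B_1,Z)$ and for $(B_2,Z\cup V_1)$ completes the induction.

The third fact concerns arbitrary self-avoiding walks by single flips, downhill or not. It says that along such a walk few spins are close to marginal stability, on average. Put
\[
K=\lceil6/\eta\rceil,\qquad \Gamma=2^K\,[9+8\log_2(Cn)].
\]

(C) {\em With high probability, every self-avoiding walk of $\ell$ steps, $1\le\ell\le Cn$, has at most $\Gamma\ell$ pairs $(t,i)$ such that $i$ is one of the spins it flips and $|h_i(\sigma^t)|\le3\delta$.}

For each such spin $i$, list the times at which $|h_i|\le3\delta$ and cut the list into consecutive groups of $2^K$, leaving a remainder of fewer than $2^K$. It suffices to show that there are at most $8\ell(1+\log_2\ell)$ groups in all. Classify a group by the power of two, $w\le\ell$, for which its last time minus its first lies in $[w,2w)$. Classify it further by the interval $[aw,(a+1)w)$, with $a$ an integer, containing its first time. There are at most $1+\log_2\ell$ values of $w$, and for each at most $2\ell/w$ intervals. So it is enough to exclude a class containing $4w$ groups.

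The groups in one class belong to distinct spins, and they all lie in a sub-walk of at most $3w$ steps. If there are $4w$ of them, at least $w$ belong to spins which that sub-walk does not flip. Each group consists of $2^K$ distinct states, and so contains $K+1$ affinely independent ones \cite{Cube}, say at times $t_0,\dots,t_K$. For each of these $w$ spins $i$ we obtain $K$ integer forms
\[
\tfrac12[h_i(\sigma^{t_b})-h_i(\sigma^{t_0})],\qquad b=1,\dots,K,
\]
with values in $[-3\delta,3\delta]$. They involve only couplings between $i$ and the spins flipped in the sub-walk. Different spins $i$ therefore use disjoint couplings, and all $Kw$ forms are linearly independent.

These forms are specified by the script of the sub-walk, the $w$ spins and the chosen times. The probability that any such configuration exists is thus at most
\[
2(2n)^{3w}\;n^w\;(4Cn)^{(K+1)w}\;(6\phi\delta)^{Kw}
=2\big[32C(24C)^Kn^{5-K\eta}\big]^w .
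\]
Since $K\eta\ge6$, the sum over $w\ge1$ is $O(1/n)$. This proves (C).

We can now assemble the proof of (I). Suppose that the event in (C) holds and that some descent of $Cn$ steps has total drop at most $\delta$. Choose a shortest non-empty block with $|B|\ge C|V(B)|$; one exists because the whole descent qualifies. If it flips $k$ distinct spins, minimality shows that its length is exactly $\ell=Ck$ and that it meets the hypothesis of (B). Its return forms therefore have rank
\begin{equation}
r\ge(1-1/C)\,k . \label{rank}
\end{equation}
Within this block, call a return {\em free} if its form is outside the span of the earlier return forms, and {\em bound} otherwise. There are $r$ free returns. The vector $x$ of their values lies in the simplex $\Delta=\{x_b>0,\ \sum_bx_b\le\delta\}$, of volume $\delta^r/r!$.

At a bound step $t$, call a spin a {\em candidate} if it has been flipped earlier in the block and if the return form produced by flipping it now would lie in the span of the earlier return forms, with value in $(0,\delta]$. Let $m_t$ be the number of candidates. The essential point is that the set of candidates is determined by $x$ and the script before step $t$, with no further knowledge of the couplings.

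The spin actually flipped is a candidate. Any candidate $i$, last flipped at step $s$, has $|h_i(\sigma^s)|=D_s/2\le\delta/2$, and so $|h_i(\sigma^{t-1})|\le3\delta$ by (\ref{return}). Hence (C) gives $\sum m_t\le\Gamma\ell$. Inserting a factor one for each step which is not bound, the inequality of arithmetic and geometric means yields
\begin{equation}
\prod_{t\ {\rm bound}}m_t\le(\Gamma+1)^\ell . \label{product}
\end{equation}

For an arbitrary $x\in\Delta$, call a script with these values of $k$, $\ell$ and $r$ {\em admissible} if each bound step flips a candidate and (\ref{product}) holds, the candidates being computed from $x$. To count admissible scripts, first fix which steps are first flips, free returns and bound returns, in at most $3^\ell$ ways. Then fix the spins and signs of the first flips, in at most $(2n)^k$ ways, and the spins of the free returns, in at most $k^r$ ways. Now imagine completing the script in time order, choosing uniformly among the candidates at each bound step. Each admissible completion is produced with probability $\prod m_t^{-1}\ge(\Gamma+1)^{-\ell}$, so there are at most $(\Gamma+1)^\ell$ of them.

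For any fixed script the vector of free values has density at most $\phi^r$. We may therefore sum over scripts under the integral over $\Delta$. The probability that some script is admissible for its own free values, with those values in $\Delta$, is at most
\[
\phi^r\,\frac{\delta^r}{r!}\,(3\Gamma+3)^{Ck}(2n)^kk^r
\ \le\ \big[2e(3\Gamma+3)^C\,n^{-\eta/2}\big]^k .
\]
Here I have used $k^r/r!\le e^k$, the bound (\ref{rank}), and $(1+\eta)(1-1/C)\ge1+\eta/2$. For each $k$ there are at most $Ck$ values of $r$. Since $\Gamma=O(\log n)$, the sum over $k\ge1$ and $r$ tends to zero. This completes the proof of (I).

Let us turn now to long descents. The idea is to replace one steep step by a `ladder' of shallow ones. Several helper spins are flipped in turn, then the original spin, and then the helpers again in reverse order. The helpers are chosen so that every one of these flips is downhill. Since they all end where they began, each step of a path can be treated in this way separately, and the process can be repeated with new helpers.

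When $J=W$, the transformation $W_{ij}\to W_{ij}\sigma_i\sigma_j$ preserves the law of the couplings, so we may start with all spins $+1$. I use the same start when $\bar J\ne0$. Fix an integer $m$, put $p=\lfloor n/\log^2n\rfloor$, and choose disjoint sets of spins $A_0,\dots,A_m$, each of size $p$. Those outside $A_0$ are the helpers, and $\bar J$ will vanish on every pair involving a helper. Throughout, $n$ is large and $c$ denotes positive constants which may depend on $m$. Write
\[
U_j=A_0\cup\dots\cup A_j,\qquad F_i^j=\sum_{l\notin U_j}W_{il}\quad(i\in U_j).
\]
Let ${\cal F}_j$ be the information consisting of the couplings within $U_j$ and the sums $F_i^j$. It includes ${\cal F}_{j-1}$, and it determines all drops along any path which flips only spins of $U_j$. Finally set
\[
y_j=\tfrac14\,3^{1-j},\qquad g_j=n^{y_j-1/4},\qquad q_j=\lfloor n^{2y_j}/\log^4n\rfloor .
\]
Then $g_0=\sqrt n$ and $g_1=1$, and for $j\ge1$
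\begin{equation}
g_{j-1}/g_j=g_j^2\sqrt n=n^{2y_j}. \label{scales}
\end{equation}
I shall construct paths $P_0,\dots,P_m$ such that $P_j$ flips only spins of $U_j$, is determined by ${\cal F}_j$, and with high probability has every drop at least $g_j$. All will have at most $n^3$ steps.

For $J=W$, let $P_0$ flip, in order of index, those $i\in A_0$ with $F_i^0\le-\sqrt n$. By the central limit theorem and independence there are at least $cp$ of them with high probability. This path is independent of the couplings within $A_0$. By (\ref{tail}) those couplings contribute at most $\sqrt n/2$ in magnitude to each field along it, with high probability. Every drop is then at least $\sqrt n$.

For the second part of (II) the landscape is sculpted so that one set of spins is driven back and forth. Put $u=\lceil\sqrt n\log n\rceil$ and let $M$ be the largest odd integer with $Mu\le p/2$. In $A_0$ choose disjoint sets $G_1,\dots,G_M$ of size $u$, and a further disjoint set $G$ of size $\lfloor p/2\rfloor$. Set $\bar J=-1$ between every $G_a$ and the complement of $U_m$, set $\bar J=(-1)^{a+1}$ between $G_a$ and $G$, and set $\bar J=0$ elsewhere. For $a=1,\dots,M$ in turn, let $P_0$ flip the spins of $G_a$ and then those of $G$.

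The field due to $\bar J$ on a spin of $G_a$ is always below $-n/3$. Once $G_1,\dots,G_a$ have been flipped, the field due to $\bar J$ on a spin of $G$ is $(-1)^au$, opposing its current sign. By (\ref{tail}), with high probability the fields due to $W$ are at most $u/2$ in magnitude all along this fixed path. Every drop is again at least $\sqrt n$, and $P_0$ now has $n^{3/2-o(1)}$ steps.

To pass from $P_{j-1}$ to $P_j$, abbreviate $g=g_j$ and $q=q_j$, and divide $A_j$ into $q$ fixed pools, each of size at least $\lfloor p/q\rfloor$. Consider a step of $P_{j-1}$ which flips spin $i$ from the state $\tau$. Choose helpers $l_1,\dots,l_q$ successively, taking $l_s$ to be the first spin $l$ of pool $s$ such that

(i) $J_{il}\tau_i\in(-g,-3g/4)$, and

(ii) flipping $l$ from $\tau$, after $l_1,\dots,l_{s-1}$ have been flipped, gives a drop $d_s\in(g,2g)$.

\noindent If no spin qualifies, take the first of the pool and declare a failure. Replace the original step by the flips
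\[
l_1,\dots,l_q,\ i,\ l_q,\dots,l_1 .
\]
Doing this for every step defines $P_j$, which is determined by ${\cal F}_j$.

In the absence of failures, the second flip of $l_s$ has drop
\[
-d_s-4J_{il_s}\tau_i\in(g,3g).
\]
The drop of the flip of $i$ changes by $4\tau_i\sum_sJ_{il_s}$, so it is at least $g_{j-1}-4qg$. This exceeds $g$ by (\ref{scales}). Thus all drops in $P_j$ are at least $g$, and it remains to show that failures do not occur.

For $l\in A_j$ and a state $\tau$ of $P_{j-1}$, write
\[
h_l(\tau)=F_l^j+b_l(\tau),\qquad b_l(\tau)=\sum_{v\in U_j\setminus\{l\}}W_{lv}\tau_v .
\]
Three events hold with high probability. First, all couplings within $U_j$ satisfy $|W_{lv}|\le\log n$. Second, for every $i\in U_{j-1}$ and either sign of $\tau_i$, each pool contains at least $cgp/q$ spins satisfying (i). Indeed each such count is binomial with mean of order $gp/q\ge\sqrt n$, so the Chernoff bound applies. Third, $|b_l(\tau)|\le\sqrt n$ for all $l\in A_j$ and all $\tau$ on $P_{j-1}$.

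The third event needs care, because $\tau$ depends on the couplings. Condition on ${\cal F}_{j-1}$, which fixes the path. For $v\in U_{j-1}$, the coupling $W_{lv}$ is one of the $N=n-|U_{j-1}|$ exchangeable summands of $F_v^{j-1}$, so its conditional mean is $F_v^{j-1}/N$. Different $v$ have disjoint sets of summands, and the couplings within $A_j$ are unaffected by the conditioning. The terms of $b_l(\tau)$ are therefore still independent, and still either Gaussian of variance at most one or confined to $[-1,1]$. With high probability all $|F_v^{j-1}|\le\sqrt n\log n$, in which case the conditional mean of $b_l(\tau)$ is $O(\sqrt n/\log n)$. There are at most $(m+1)p$ terms, so by (\ref{tail}) a deviation of $\sqrt n/2$ has probability at most $2e^{-c\log^2n}$. A union bound over $l$ and $\tau$ gives the claim.

Neither these three events nor $P_{j-1}$ involves the couplings between $A_j$ and the complement of $U_j$. Condition on all the other couplings and suppose that the three events hold. The sums $F_l^j$, $l\in A_j$, are then independent. By the local limit theorem \cite{Standard}, each has density at least $c/\sqrt n$ on $[-3\sqrt n,3\sqrt n]$.

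The choice of $l_1,\dots,l_{s-1}$ uses only the sums belonging to earlier pools. Given those, the field on a spin $l$ of pool $s$ is $F_l^j$ plus a known quantity of magnitude at most $\sqrt n+2q\log n\le2\sqrt n$. Condition (ii) thus asks that $F_l^j$ lie in a given subinterval of $[-3\sqrt n,3\sqrt n]$ of length $g/2$. This has probability at least $cg/\sqrt n$, independently for each spin satisfying (i). By (\ref{scales}) the probability of failure at this stage is at most
\[
\exp\Big(-\frac{c\,g^2p}{q\sqrt n}\Big)\le e^{-c\log^2n}.
\]
There are at most $n^4$ stages in all, so with high probability none fails. This completes the construction.

Each level multiplies the length of the path by $2q_j+1\ge g_{j-1}/(g_j\log^4n)$. Hence $P_m$ is longer than $P_0$ by a factor of at least $n^{3/4-y_m}/\log^{4m}n$. The two initial paths have lengths $n^{1-o(1)}$ and $n^{3/2-o(1)}$, and choosing $m$ so that $y_m<\eta$ proves both parts of (II).

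The scope of the two results is different. The upper bound places no restriction on the shapes of the densities beyond the bound $\phi$, so it applies to a symmetric memory network with independent noise added to every synapse. It also applies to noisy circuit partitioning when balance is imposed by a penalty proportional to $(\sum_i\sigma_i)^2$, since this only shifts the couplings. It does not cover a strict balance constraint, which requires spins to be exchanged in pairs \cite{Swap}. The lower bound concerns a deliberately slow rule, and says nothing about steepest descent or random updating.

Two questions remain; (i) what is the true exponent of $T$, and (ii) does any polynomial bound survive when only the bonds of an arbitrary graph are perturbed \cite{Sparse}? On the first, the bounds proved here do not meet. The simulations \cite{Numerics} suggest that the exponent for the spin glass is at least about $2$, and I have not reached that value from either side. What is now established is that, even with purely random couplings, downhill motion can flip the average spin a polynomially large number of times before it comes to rest.

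{\bf Acknowledgements}
The proof of (I) builds on earlier ideas. Return forms and the density estimate come from \cite{ER}. Minimal blocks, and the use of a once-flipped spin to separate forms, come from \cite{ABPW}. The simplex volume, and a rank bound by the number of repeated spins of which (A) is a version, come from \cite{BCC}. Auxiliary spins were used to tune energy changes, for three-spin moves on a specially built graph, in \cite{MS}. To my knowledge the induction in (B), the estimate (C) with its use in counting bound steps, and the ladder construction are new.

\begin{thebibliography}{99}
\bibitem{Density} Choose $r$ couplings on which the coefficient matrix is non-singular, and condition on the rest. The determinant is a non-zero integer, so the change of variables cannot raise the density above $\phi^r$. See \cite{ER,ABPW}.
\bibitem{Cube} A point of a $d$-dimensional affine subspace is determined by a suitable $d$ of its coordinates, so the subspace contains at most $2^d$ points of $\{-1,1\}^n$.
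\end{thebibliography}

\end{document}
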